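# Bose Glass and Weak Superfluidity in Twisted Optical Lattices: Exact Results

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of bosons in twisted optical potentials find fragile superfluids at commensurate angles and a Bose glass at incommensurate ones. At finite size and temperature, however, a glass is hard to distinguish from a very weak superfluid. Here we remove both restrictions for hard-core bosons in the tight-binding regime. For almost every pair of twist angle and period ratio, and weak but nonzero tunnelling, we prove that the ground state is a Bose glass at most fillings. Coherence decays exponentially, the superfluid stiffness vanishes, and the compressibility is positive. For exactly equal periods, we bound the superfluid critical temperature at all chemical potentials. At weak tunnelling, it is exponentially small in the moiré period for commensurate angles, and smaller than any power of the tunnelling for almost all angles.

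---

Two optical lattices with a relative twist give ultracold atoms access to both periodic moiré patterns and quasicrystals [1]. In the latter, repulsive bosons are expected to form a Bose glass (BG), a compressible insulator [2]. Quantum Monte Carlo (QMC) calculations [3] and experiments [4] support this in eightfold potentials. For twisted square lattices, Johnstone *et al.* [5] found insulating plateaus separated by weak superfluid (SF) domains at two commensurate angles, and a BG at two nearby incommensurate ones. Their QMC samples span about 20 lattice periods, at finite temperature. Later work has supplied effective tight-binding models [6] and cluster mean-field phase diagrams of bilayers [7].

These results leave the incommensurate ground state undecided. The effective tunnellings in Ref. [5] go below $10^{-10}$ recoil energies, and a SF at such a scale would look compressible and insulating in a simulation. Rigorous results exist for gapped insulators in a staggered potential [8], and for disordered or quasiperiodic chains, where fermionic methods apply [9]. Neither approach reaches a gapless two-dimensional Bose gas.

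In this Letter, we prove that twisted lattices host a BG at zero temperature and in the thermodynamic limit. We also turn weak superfluidity into bounds on the critical temperature of the interacting gas. Full proofs are in the Supplemental Material.

*Model.—* We take one square lattice to be deep and the repulsion to be strong. The atoms are then hard-core bosons on sites $x\in\mathbb Z[i]$, written as complex numbers, and the second lattice shifts the site energies:

$$H=-J\sum_{\langle x,y\rangle}(b_x^\dagger b_y+b_y^\dagger b_x)+\sum_x[v(\phi+\omega x)-\mu]\,n_x, \tag{1}$$

$$v(z)=\cos(2\pi\,\mathrm{Re}\,z)+\cos(2\pi\,\mathrm{Im}\,z).$$

Here $\omega=(a/a')e^{i\theta}$ combines the twist angle $\theta$ with the ratio of the two periods, and $\phi\in\mathbb C/\mathbb Z[i]$ is the relative displacement. Energies and the temperature $T=1/\beta$ are in units of the amplitude of the second lattice. The potential is commensurate when $\omega=k/q$ with coprime $k,q\in\mathbb Z[i]$, and its moiré period is then $\ell=|q|$.

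Let $\|\cdot\|$ be the maximum norm, $Q_L(x)=\{y:\|y-x\|\le L\}$, and $Q_L=Q_L(0)$. We use three observables.

- The coherence $G(x,y)=\max_{0\le t\le\beta}\langle b_x(t)b_y^\dagger\rangle$, with $t$ the imaginary time. It bounds the one-body density matrix.
- The stiffness $\Upsilon_R$. This is the second derivative of the free energy with respect to a flux threading $Q_R$, closed into a cylinder.
- The compressibility $\kappa=d\rho/d\mu$, where $\rho$ is the ground-state density of the infinite system.

For incommensurate $\omega$ and $J=0$, the compressibility is the probability density $\kappa_0(\mu)$ of $v$, which is bounded below on $(-2,2)$. Throughout, $c>0$ denotes absolute constants, and $C$ denotes constants that may depend on $\omega$.

*Bose Glass.—* Our main result holds for a set of *admissible* $\omega$, defined by two Diophantine conditions in Sec. II. This set has full measure in $\mathbb C$. It also contains every $\omega$ with $\omega^2\in\mathbb Q(i)$ and $|\omega|^2$ irrational. An example close to the geometry of Ref. [5] is $\omega^2=(10+14i)/17$, for which $\theta\approx27.23^\circ$ and $a/a'\approx1.006$.

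**Theorem 1.** *Let $\omega$ be admissible and $0<J<J_0(\omega)$. There is a set $\mathcal M$ of chemical potentials, whose complement has measure at most $CJ^c$, with the following property. For every $\phi$ and almost every $\mu\in\mathcal M$, there is a constant $C'$ such that, at all $T\ge0$ and in all rectangular samples,*

$$G(x,y)\le e^{-\|x-y\|/2}\quad\text{whenever}\quad\|x-y\|\ge C'(1+\|x\|)^{1/100}, \tag{2}$$

*and, for all large $R$,*

$$|\Upsilon_R|\le C'e^{-R/5}. \tag{3}$$

*Moreover,*

$$\int d\mu\,|\kappa(\mu)-\kappa_0(\mu)|\le CJ^c. \tag{4}$$

The case $T=0$ is the limit $T\to0$ at fixed sample size. Equation (2) excludes condensation, since no orbital in $Q_R$ holds more than $O(R^{1/50})$ atoms. Equation (4) shows that the insulator is not merely a staircase of density-wave plateaus. It gives $\int_{\mathcal M}\kappa\,d\mu\ge1-CJ^c$, so the ground state is a BG at all fillings outside a set of measure $CJ^c$.

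The proof has three ingredients. The first is an inequality of Simon–Lieb type [10], valid in an arbitrary potential, which bounds $G$ through the properties of an isolated box. We derive it from the Lee–Yang property of Asano and of Suzuki and Fisher [11] (see Ref. [12] for recent developments), together with an exchange argument of Anari *et al.* [13].

The second is that a region of size $L$ contains far fewer than $L$ boxes that are resonant with $\mu$. Such sublinear bounds drive single-particle multiscale analysis [14], where they rest on the polynomial degree of a determinant. In the many-body problem that degree is exponential in the volume. We use concavity properties of ground-state energies instead, with lattice-point counting in the spirit of Jarník [15].

The third concerns the energies needed to add one atom to a box. We show that most of them, and their gradients in $\phi$, survive a doubling of the box. This yields Eq. (4).

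*Weak Superfluids.—* Call the gas normal at temperature $T$ if $G$ decays exponentially, uniformly over rectangular samples, and $\Upsilon_R\to0$. Let $T_c$ be the lowest temperature above which it is always normal.

**Theorem 2.** *The following bounds hold for every $\phi$.*

*(a) For equal periods, any commensurate angle and any $\mu$,*

$$T_c\le J^{c\ell^{1/3}}\ \text{ if }J\le c\ell^{-24},\qquad T_c\le J^{c\ell}\ \text{ if }J<J_0(\ell). \tag{5}$$

*(b) For equal periods, almost every angle, any $\mu$ and $J<J_0(\theta)$,*

$$T_c\le\exp(-J^{-c}). \tag{6}$$

*(c) Fix $\omega$, $J$ and $\mathcal M$ as in Theorem 1. For any geometry $\omega'\ne\omega$ close enough to $\omega$, and any $\mu\in\mathcal M$,*

$$T_c\le\exp(-|\omega'-\omega|^{-c}). \tag{7}$$

*Along commensurate approximants with $|\omega'-\omega|=O(\ell^{-2})$ and $\ell\to\infty$, the values $\mu\in\mathcal M$ with $T_c>0$ have total measure at most $\exp(-\ell^c)$.*

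Part (a) concerns the angles $\theta_{m,n}$ of Ref. [5], where the temperature scale was estimated from single-particle bandwidths. Here the bound holds for the interacting gas at every commensurate angle. Part (c) describes the approach to the BG at fixed tunnelling: both the height and the width of the SF domains vanish faster than any power of $1/\ell$.

*Conclusions.—* We have shown that the BG of a generic twisted lattice persists to zero temperature, and we have bounded how robust any SF can be in nearby and equal-period geometries.

The results have definite limits. They concern Eq. (1), not the continuum model of Ref. [5]. The thresholds on $J$ are not optimised and lie far below experimental values. We give no lower bound on $T_c$. Finally, Theorem 1 does not cover exactly equal periods, for which we prove only Eqs. (5) and (6). When $|\omega|=1$, all the numbers $\omega x+\bar x$ lie on one line, and our counting cannot exclude resonant channels along the corresponding mirror axes. Whether such channels exist remains open.

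---

# Supplemental Material

We first derive the correlation inequalities (Sec. I), define admissible geometries (Sec. II) and count resonances (Sec. III). We then prove Theorem 1 (Secs. IV and V) and Theorem 2 (Sec. VI).

## I. Correlation inequalities

In this section, the hard-core bosons live on any finite graph of degree at most four. Site energies are arbitrary and tunnellings lie in $[0,J]$.

An *insertion* is an operator $b_x$ or $b_x^\dagger$ at some imaginary time, with equal times ordered in a fixed way. Let $p(S)$ be the time-ordered thermal average of a set $S$ of insertions. All matrix elements involved are nonnegative, so $p\ge0$, and Hölder's inequality for traces gives $p\le1$. Also, $p(S)=0$ unless $S$ is *neutral*, meaning that it has equally many $b$ and $b^\dagger$. By transposition and cyclicity of the trace, $G(x,y)$ is symmetric and bounds every two-point function between $x$ and $y$.

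**Lemma 1.** *For $i\in S$ and any weights $w_j>0$,*

$$p(S)\le\Big[\sum_{j\in S\setminus i}w_j\,p(ij)\Big]\Big[\sum_{j\in S\setminus i}\frac{p(S\setminus ij)}{w_j}\Big]. \tag{S1}$$

*For neutral pairs $\{1,2\}$ and $\{3,4\}$,*

$$|p(1234)-p(12)p(34)|\le2\max_{i\in\{1,2\},\,j\in\{3,4\}}p(ij). \tag{S2}$$

The proof adapts Refs. [11–13]. Related four-variable inequalities appear in Ref. [16].

*Proof.* Call a multi-affine polynomial *stable* if it vanishes identically, or has no zero with all variables in the open right half-plane. By Hurwitz's theorem, stability survives limits, including setting a variable to zero.

It also survives the contraction $a_0+a_1z+a_2z'+a_3zz'\mapsto a_0+a_3$, where the $a_j$ depend on the other variables. To see this, fix those variables in the half-plane, put $z=z'=(1+u)/(1-u)$, and multiply by $(1-u)^2$. The resulting quadratic has no root in $|u|<1$. Its constant and leading coefficients, $A_\pm=a_0+a_3\pm(a_1+a_2)$, thus obey $A_+\ne0$ and $|A_-|\le|A_+|$. Hence $A_++tA_-$ is stable for $0<t<1$, and we let $t\to1$.

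Associate with an operator $O$ the polynomial $\sum\langle n|O|n'\rangle z^nz'^{n'}$. Products and traces of operators are then contractions. Three kinds of operator have stable polynomials:

- $e^{-t\epsilon n_x}$ gives $1+e^{-t\epsilon}zz'$.
- $1+hb_x^\dagger$ gives $z(1/z+z'+h)$, which is stable in all three variables. The same holds for $1+hb_x$.
- $e^{t(b_1^\dagger b_2+b_2^\dagger b_1)}$ with $t\ge0$ gives $\det(1+ZUZ'U^\dagger)$, by the Cauchy–Binet formula.

In the last item, $Z$ and $Z'$ are the diagonal matrices of the variables. The matrix $U$ has $|U_{11}|^2=|U_{22}|^2=\cosh t$ and $|U_{12}|^2=|U_{21}|^2=\sinh t$. Its phases are chosen so that $|\det U|=1$, which is possible because $e^{-t}\le1\le e^t$. The determinant is nonzero because $Z^{-1}+UZ'U^\dagger$ has a positive definite Hermitian part.

By Trotter's formula, $P(h)=\sum_{S'\subset S}p(S')\prod_{j\in S'}h_j$ is therefore stable. Assume $p(S)>0$, and set $h_i=1$ and $h_j=tw_j$ for $j\neq i$. This gives a real polynomial $\sum c_kt^k$ of odd degree $d=|S|-1$, with roots $-r_l$ such that $\mathrm{Re}\,r_l\ge0$. One root is real, so

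$$\frac{c_1}{c_0}\,\frac{c_{d-1}}{c_d}=\sum_l\frac1{r_l}\,\sum_lr_l\ge1.$$

Only even sets contribute to $P$, so this is Eq. (S1), with $p(S)p(\emptyset)$ on the left.

For four insertions, optimising the weights gives

$$\sqrt{p(1234)}-\sqrt{p(12)p(34)}\le\sqrt{p(13)p(24)}+\sqrt{p(14)p(23)}.$$

The same argument applied to the stable polynomial $h_1h_2P(1/h_1,1/h_2,h_3,h_4)$ reverses the sign of the left side. One term on the right vanishes by neutrality, and Eq. (S2) follows from $p\le1$. ∎

For a set $B$ of sites, let $E_N$ be the lowest $N$-atom energy of the isolated system $B$ at $\mu=0$. Let $\hat E_N$ be its lower convex envelope in $N$. We call the $|B|$ numbers $\hat E_N-\hat E_{N-1}$ the *levels* of $B$.

Suppose $\mu$ is at distance at least $\delta>0$ from all levels. The ground state then has one atom per level below $\mu$, and states with any other atom number lie at least $\delta$ higher. Their total thermal weight is at most $2^{|B|}e^{-\beta\delta}$. Inserting eigenstates also bounds each two-point function of $B$ by

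$$2^{|B|}e^{-\delta\min(t,\beta-t)}, \tag{S3}$$

where $t$ is the time difference.

**Lemma 2.** *Let $x\in B$ and $y\notin B$. Let $\nu$ bonds join $B$ to its complement, and let $\partial B$ be the set of their endpoints on both sides. Suppose that the isolated system has $G_B(x,u)\le\varepsilon\le1$ for $u\in B\cap\partial B$, and that its levels are at distance at least $\delta\ge0$ from $\mu$. Then*

$$G(x,y)\le\varepsilon\,(X+4X^2)\max_{z\in\partial B}G(z,y),\qquad X=2\nu J\min\Big\{\beta,\ \frac{2\,[|B|+2+\ln(1/\varepsilon)]}{\delta}\Big\}. \tag{S4}$$

*Proof.* Expand $\langle b_x(t)b_y^\dagger\rangle$ in a Dyson series in the $\nu$ bonds. An event $j$ consists of a bond, a direction and a time. We write $\int dj$ for the sum and integral over events, weighted by the tunnelling. Each event puts one insertion inside $B$ and one outside. The weight of a set $S$ of events is the average $p_B(x\cup S)$ in the isolated system $B$, times a nonnegative factor from the outside.

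Let $g_j$ be the smaller of $\varepsilon$ and the bound (S3), so that $p_B(xj)\le g_j$. Integration over time gives $\int dj\sqrt{g_j}\le\sqrt\varepsilon X$ and $\int dj\,g_j\le\varepsilon X$. Equation (S1) with $w_j=g_j^{-1/2}$ yields

$$p_B(x\cup S)\le\sum_{j\in S}\Big[g_j+\sum_{l\in S\setminus j}\sqrt{g_jg_l}\Big]\,p_B(S\setminus j).$$

Resumming all events other than $j$ and $l$ restores averages in the full system:

$$\langle b_x(t)b_y^\dagger\rangle\le\int dj\,g_j\,p(j_{\rm out}\,y)+\iint dj\,dl\,\sqrt{g_jg_l}\;p(j_{\rm out}\,l_{\rm in}\,l_{\rm out}\,y).$$

Apply Eq. (S1) to the last average, with $i=y$ and unit weights. Each bracket has at most two nonzero terms, so this average is at most $4\max_{z\in\partial B}G(z,y)$. ∎

We need two consequences. First, suppose that all sites at distance less than $D$ from $x$ have energies at least $\delta\ge200J$ away from $\mu$. Iterating Lemma 2 with single-site sets, for which $X\le48J/\delta$, gives

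$$G(x,y)\le(100J/\delta)^D\max_{z\in Q_D(x)}G(z,y)\qquad\text{for }\|x-y\|\ge D. \tag{S5}$$

Second, Eq. (S2) and Duhamel's formula bound the response to the tunnelling $J_{uu'}$ on one bond:

$$|\partial\langle n_x\rangle/\partial J_{uu'}|\le4\beta\max\{G(x,u),G(x,u')\}. \tag{S6}$$

## II. Admissible geometries

From now on $L$ is a power of two and $s=1/50$. For $m=(x,k)\in\mathbb Z[i]^2$, write $m^*=\omega x-k$. We call $\omega$ *admissible* if the following hold for all large $L$.

**(A1)** If $0<|x|\le3L$, then $|x|\,|m^*|\ge L^{-s/4}$.

**(A2)** If $m$ and $m'$ are linearly independent over $\mathbb R$, with $|x|,|x'|\le3L$ and $|m^*|,|m'^*|\le2L^{s-1}$, then $W=\mathrm{Im}(\overline{m^*}\,m'^*)$ satisfies $|W|\ge L^{-5/2}$.

**Lemma 3.** *Almost every $\omega$ is admissible. So is every $\omega$ with $\omega^2\in\mathbb Q(i)$ and $|\omega|^2\notin\mathbb Q$.*

*Proof.* Restrict $\omega$ to a bounded disc. By the Borel–Cantelli lemma, $\inf_{x\neq0,\,k}|x|^{1+s/8}|m^*|>0$ for almost every $\omega$. This gives (A1).

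Assume (A1) at scale $L$, and take a pair as in (A2). Write $m$ as a $\mathbb Z[i]$-multiple of a vector $m_0=(x_0,k_0)$ with coprime entries. By (A1), $|x_0|\ge L^{1-5s/4}/2$. The Gaussian integer $\Delta=xk'-x'k=x'm^*-xm'^*$ obeys $|\Delta|\le12L^s$.

If $\Delta=0$, then $m'$ is also a $\mathbb Z[i]$-multiple of $m_0$. Hence $|W|\ge|m_0^*|^2\ge L^{-2-s/2}/9$, as required.

Let $\Delta\ne0$. Given $m$ and $\Delta$, the vector $m'$ is fixed up to multiples of $m_0$. Each $m$ thus has at most $CL^{2s}L^{5s/2}$ partners $m'$. In terms of $z=m^*$,

$$W=|z|^2\,\mathrm{Im}(x'/x)-\mathrm{Im}(\bar z\Delta/x),\qquad|\Delta/x|\ge1/(3L).$$

At fixed $|z|$, the arguments of $z$ with $|W|<L^{-5/2}$ have measure at most $C(L^{3/2}|z|)^{-1/2}$. Integrating over $|z|\le2L^{s-1}$, the pair excludes a set of $\omega$ of area at most $CL^{3s/2-9/4}/|x|^2$. There are $O(|x|^2)$ values of $k$ for each of $O(L^2)$ values of $x$. The total excluded area is $O(L^{6s-1/4})$, which is summable over powers of two. This proves the first claim.

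For the second claim, none of $\omega^2$, $\bar\omega^2$, $\omega^2\bar\omega^2$ is a square in $\mathbb Q(i)$. So $1,\omega,\bar\omega,\omega\bar\omega$ are linearly independent over $\mathbb Q(i)$. Condition (A1) follows because $\omega^2x^2-k^2$ is nonzero and has a bounded denominator.

Next, $2iW$ is a combination of these four numbers with coefficients in $\mathbb Z[i]$. The coefficients do not all vanish. Otherwise $(zx'-k')/(zx-k)$ would be real for all complex $z$, hence a real constant. The product of the four expressions obtained by $\omega\to\pm\omega$ and $\bar\omega\to\pm\bar\omega$ is thus a nonzero element of $\mathbb Q(i)$ with bounded denominator. The three factors other than $2iW$ are $O(L^s)$, $O(L^s)$ and $O(L^2)$. Therefore $|W|\ge L^{-2-2s}/C$, which gives (A2). ∎

## III. Counting resonances

Each level of a rectangle $B$ in model (1) is a periodic function $F(\phi)$. It satisfies

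$$|\nabla F|\le K,\qquad\int|\nabla\nabla F|\le K,\qquad K=C|B|, \tag{S7}$$

where the Hessian is understood as a measure. Indeed, $\hat E_N$ is a minimum of convex combinations of expectation values of $H$, and these have first and second derivatives bounded by $C|B|$. So $\hat E_N$ is Lipschitz and its Hessian is bounded above by $C|B|$. By periodicity the Hessian has zero mean, which bounds its total mass.

Fix $\sigma=1/400$ and $A=2\times10^4$. Put $\delta_L=L^{-A}$ and $\eta_L=L^{-A-3}$. Let $\lambda=\lambda(L)$ be the largest power of two not exceeding $L^{\sigma/20}$. For large $L$,

$$L^{-2.6}\le\eta_\lambda<\delta_\lambda\le L^{-2}.$$

Call a site $x$ *$L$-resonant* if some rectangle inside $Q_L(x)$ has a level at distance less than $\delta_L$ from $\mu$. This condition involves at most $CL^6$ levels. Let $\mathcal N_L(\mu)$ be the maximum over $\phi$ of the number of $\lambda$-resonant sites in $Q_L$.

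**Lemma 4.** *For admissible $\omega$ and large $L$, $\int\mathcal N_L\,d\mu\le C\lambda^8L^{1-3\sigma}$.*

*Proof.* Translating a rectangle by $x$ replaces $\phi$ by the phase $\phi+\omega x$. It therefore suffices to treat one of the $C\lambda^6$ level functions $F$, with $K=C\lambda^2$, and to count the $x\in Q_L$ with $|F(\phi+\omega x)-\mu|<\delta_\lambda$.

Divide the torus into square cells of side $r\in[L^{s-1}/2,L^{s-1}]$. Two phases in one cell differ by some $m^*$ with $|x|\le3L$ and $|m^*|\le2L^{s-1}$. We obtain two counts, both uniform in $\phi$.

1. By (A1), phases are at least $L^{-1-s/4}/3$ apart. A cell thus holds at most $CL^{5s/2}$ of them.
2. A strip of width $w=L^{-5/2}/(4r)$ within a cell holds at most $CL^{5s/8}$. Indeed, differences in the strip have $|W|<L^{-5/2}$. By (A2), their vectors $m$ are integer multiples of a single $m_0$. With $j+1$ phases, some multiple is at least $j$, and (A1) gives $j^2L^{-s/4}\le6L^s$.

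In two dimensions, $W^{2,1}$ embeds in $L^\infty$ [17]. Combined with Poincaré's inequality and mollification, this shows that on each cell $F$ is within $e$ of an affine function, where $e\le C\int_{\rm cell}|\nabla\nabla F|$. By scaling, $C$ does not depend on $r$. Let $p$ be the slope of the affine function. Since $\delta_\lambda\le r^2$, we have $\sum_{\rm cells}(e+\delta_\lambda)\le CK$.

If $w|p|\ge2(e+\delta_\lambda)$, the resonant phases in the cell lie in a strip of width $w$. They exist only for $\mu$ in an interval of length $CKr$. All such cells together contribute at most

$$r^{-2}\cdot CKr\cdot L^{5s/8}\le CKL^{1-3\sigma}$$

to the integral.

In any other cell, resonances exist only for $\mu$ in an interval of length $C(e+\delta_\lambda)r/w$. These cells contribute at most $CK(r/w)L^{5s/2}\le CKL^{1/2+9s/2}$, which is smaller. ∎

Let $L_0$ be the largest power of two with $JL_0^{A+1}\le1$. We take $J_0$ so small that $\lambda(L_0)$ is large. Define

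$$\mathcal M=\{\mu:\ \mathcal N_L(\mu)\le L^{1-\sigma}\text{ for all }L\ge L_0\}.$$

By Markov's inequality, its complement has measure at most $C\sum_{L\ge L_0}\lambda^8L^{-2\sigma}\le CL_0^{-\sigma}\le CJ^c$.

## IV. Decay of coherence and stiffness

**Lemma 5.** *Let $\mu\in\mathcal M$ and $L\ge\lambda(L_0)$, and suppose that $x$ is not $L$-resonant. Consider a system as in Sec. I, on a subgraph of the square lattice or of the cylinder. Assume that its part inside $Q_L(x)$ is model (1) on a rectangle containing $x$, with site energies changed by at most $\eta_L$. Then, at all temperatures, $G(x,y)\le e^{-L}$ for $\|x-y\|\ge L$.*

*Proof.* We prove $G(x,y)\le e^{-\gamma_LL}$ by induction, with $\gamma_L=2$ for $L\le L_0$ and $\gamma_L=\gamma_\lambda-\lambda^{-1/2}$ otherwise. Successive scales grow so fast that $\gamma_L\ge1$. All boxes below are intersected with the sample. The change of site energies moves levels by at most $18L^2\eta_L$, so every rectangle in $Q_L(x)$ has its levels at least $\delta_L/2$ away from $\mu$.

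For $L\le L_0$, single sites count as rectangles, and Eq. (S5) gives $G(x,y)\le(200/L_0)^L\le e^{-2L}$.

For $L>L_0$, set $M(r)=\max_{z\in Q_r(x)}G(z,y)$. Call a radius $r\le L-\lambda-2$ *clean* if no $\lambda$-resonant site lies at distance $r$ or $r+1$ from $x$. For such $r$ we apply Lemma 2 twice.

First take $B=Q_r(x)$ and $\varepsilon=1$. This gives $M(r)\le L^C\max_{z\in\partial B}G(z,y)$. For each such $z$, take next $B=Q_\lambda(z)$. The induction hypothesis, applied to this isolated box, allows $\varepsilon=e^{-\gamma_\lambda\lambda}$. Hence

$$M(r)\le L^Ce^{-\gamma_\lambda\lambda}\,M(r+\lambda+2). \tag{S8}$$

Start at $r=0$. Use Eq. (S8) at clean radii and $M(r)\le M(r+1)$ at the others. At most $2L^{1-\sigma}$ radii are not clean, so Eq. (S8) is used at least $(L-2L^{1-\sigma})/(\lambda+2)-1$ times. Since $M\le1$, the decay rate is at least $\gamma_\lambda-C(\ln L)/\lambda\ge\gamma_L$. ∎

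*Proof of Eq. (2).* Fix $\phi$. The values of $\mu$ for which some site of $Q_{L^{100}}$ is $L$-resonant have measure at most $CL^{206-A}$. For almost every $\mu$, this happens for finitely many $L$ only. Now apply Lemma 5 with the largest $L\le\|x-y\|$. ∎

*Proof of Eq. (3).* Place a phase $\Phi_1$ on the central column of bonds, and a phase $\Phi_2$ on the seam that closes the cylinder. By gauge invariance, the free energy depends only on $\Phi_1+\Phi_2$. Its mixed derivative gives

$$\Upsilon_R=-\int_0^\beta dt\,\big[\langle I_1(t)I_2\rangle-\langle I_1\rangle\langle I_2\rangle\big], \tag{S9}$$

where $I_1$ and $I_2$ are the currents through the two columns. By Eq. (S2), the integrand is at most $CR^2$ times the largest two-point function between the columns at time difference $t$.

For large $R$, Lemma 5 with $R/4\le L\le R/2$ bounds these functions by $e^{-R/4}$. The cylinder has $(2R+1)^2$ levels. By the Borel–Cantelli lemma, almost every $\mu$ is at least $R^{-4}$ away from all of them when $R$ is large. Combining the bound $e^{-R/4}$ with Eq. (S3) gives $|\Upsilon_R|\le CR^8e^{-R/4}$, uniformly in $\beta$. ∎

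## V. Compressibility

Let $S_L$ be a square of $L\times L$ sites, with levels $F_j(\phi)$. Cutting a large sample into such squares changes its energy per site by $O(J/L)$. The phases $\omega x$ are equidistributed, because an infinite subgroup of the torus that is invariant under multiplication by $i$ is dense. The ground-state energy per site therefore has a thermodynamic limit independent of $\phi$. By concavity in $\mu$, the measures

$$L^{-2}\sum_j\int d\phi\ \delta(\mu-F_j(\phi)) \tag{S10}$$

converge weakly to $d\rho$. We bound them below by a density that does not depend on $L$.

Fix a smooth cutoff $0\le\chi\le1$, with $\chi(p)=0$ for $|p|\le1$ and $\chi(p)=1$ for $|p|\ge2$.

**Lemma 6.** *If $F$ satisfies Eq. (S7) and $g>0$, then $\int d\phi\,\chi(\nabla F/g)\,\delta(\mu-F)$ is a function of $\mu$ whose total variation and supremum are at most $CK/g^2$.*

*Proof.* The map $Y(p)=\chi(p/g)\,p/|p|^2$ has Lipschitz constant $C/g^2$. For any test function $u$,

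$$\Big|\int u'(F)\,\chi(\nabla F/g)\Big|=\Big|\int u(F)\,\mathrm{div}\,Y(\nabla F)\Big|\le CKg^{-2}\sup|u|.$$

This bounds the total variation. The support is compact, so it also bounds the supremum. ∎

Let $f_L(\mu)$ be the expression (S10) with the weight $\chi(L_0\nabla F_j)$ inserted. By Lemma 6, its total variation is at most $CL^4$ for $L\ge L_0$.

**Lemma 7.** *For $L\ge2L_0$, $\int_{\mathcal M}(f_{L/2}-f_L)_+\,d\mu\le CL^{-\sigma/2}$. Also, $\int|f_{L_0}-\kappa_0|\,d\mu\le C/L_0$.*

*Proof.* We compare the $L^2$ levels of $S_L$ with the $L^2$ levels of its four isolated quadrants. The latter produce $f_{L/2}$.

*Step 1: a grid of chemical potentials.* Divide the $\mu$ axis into intervals of length $h=L^{-12}$. Discard $\phi$ in two cases.

- One of the $2L^2$ levels is within $L^{-16}$ of a grid point. Averaging over the offset of the grid shows that, for some offset, these $\phi$ have measure $O(L^{-2})$.
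- Two levels are within $h$ of each other, but their gradients differ by more than $2L^{-2}$. Apply Lemma 6 to their difference, with $g=L^{-2}$, and sum over the $O(L^4)$ pairs. These $\phi$ also have measure $O(L^{-2})$.

For the remaining $\phi$, all levels in one interval have the same weight up to $C/L$. It is then enough to compare the numbers of levels. We do so at $\beta=L^{19}$. At a grid point, the mean atom number of $S_L$, or of a quadrant, equals its number of levels below $\mu$ up to $L^22^{L^2}e^{-L^3}$.

Group the intervals into blocks of length $\eta_\lambda$. In each block that meets $\mathcal M$, choose a point of $\mathcal M$. Call a site *marked* for that block if it is $\lambda$-resonant at the chosen point. There are at most $L^{1-\sigma}$ marked sites in $S_L$. For unmarked sites, Lemma 5 applies at scale $\lambda$ throughout the block.

*Step 2: unmarked sites do not fill.* Let $x$ be unmarked, in $S_L$ or in its isolated quadrant. Switch off the bonds leaving $Q_\lambda(x)$ continuously. By Lemma 5 and Eq. (S6), $\langle n_x\rangle$ changes by at most $C\lambda\beta e^{-\lambda}$.

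The isolated box has no level within $\delta_\lambda/2$ of the block. Up to a weight $2^{9\lambda^2}e^{-\beta\delta_\lambda/2}$, its state is a fixed canonical state, independent of $\mu$. So $\langle n_x\rangle$ varies by at most $e^{-\lambda/2}$ across the block. Summing over sites, the quadrants have at most $L^{1-\sigma}+1$ levels in the block.

*Step 3: most levels are unaffected by the cut.* Let $\Gamma$ be the set of endpoints of the bonds between quadrants. Call a block *good* if no marked site of $S_L$ is within distance $\lambda+2$ of $\Gamma$. In a good block, Step 2 covers all sites within that distance.

For any other site $x$, apply Lemma 2 with $\varepsilon=1$ and $B=\{z:\mathrm{dist}(z,\Gamma)\ge\lambda+2\}$. Here $X\le CL^2\beta$. Each $z\in\partial B$ is unmarked, and $Q_\lambda(z)$ avoids $\Gamma$. Lemma 5 therefore gives $G(x,y)\le L^Ce^{-\lambda}$ for $y\in\Gamma$, whatever the strength of the bonds between quadrants. By Eq. (S6), removing those bonds changes $\langle n_x\rangle$ by at most $e^{-\lambda/2}$.

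Across each interval of a good block, the atom numbers of the cut and uncut systems thus increase by the same amount, up to $CL^2e^{-\lambda/2}$. Numbers of levels are integers, so they are equal.

*Step 4: the remaining blocks.* There are $O(\lambda L)$ sites near $\Gamma$. Each involves $O(\lambda^6)$ levels, and each level marks it in $O(\delta_\lambda/\eta_\lambda)=O(\lambda^3)$ blocks. So at most $C\lambda^{10}L$ blocks are not good. By Step 2, they contain at most $C\lambda^{10}L^{2-\sigma}\le CL^{2-\sigma/2}$ quadrant levels.

Integrating over $\phi$ gives

$$\sum_I\Big(\int_I(f_{L/2}-f_L)\,d\mu\Big)_+\le CL^{-\sigma/2},$$

where $I$ runs over the intervals that meet $\mathcal M$. Replacing $f_L$ or $f_{L/2}$ by its averages over intervals costs $ChL^4$ in $L^1$ norm. This proves the first claim.

For the second, take $L=L_0$ and compare the levels of $S_L$ with the site energies $v(\phi+\omega x)$. After ordering, they differ by at most $4JL^2<L^{-16}$. Step 1 then applies to these two families, with equal numbers in every interval. Removing the cutoff from the site energies costs $O(L_0^{-2})$, since the critical points of $v$ are nondegenerate. ∎

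*Proof of Eq. (4).* Put $f=\inf_{L\ge L_0}f_L$. Summing Lemma 7 over $L$ gives $\int_{\mathcal M}(\kappa_0-f)_+\le CL_0^{-\sigma/2}$. The function $\kappa_0$ has only a logarithmic singularity and is square integrable. Its integral outside $\mathcal M$ is therefore also at most $CL_0^{-\sigma/2}$.

Every measure (S10) dominates $f\,d\mu$. So does their limit $d\rho$, and hence $\kappa\ge f$ almost everywhere. Finally, $\int\kappa\le1=\int\kappa_0$, so

$$\int|\kappa-\kappa_0|\le2\int(\kappa_0-\kappa)_+\le CJ^c.\qquad∎$$

## VI. Bounds on the critical temperature

The gas is normal at $T>0$ if, for some $R_0$,

$$G(x,y)\le\tfrac12\max_{z\in Q_{R_0}(x)}G(z,y)\qquad\text{whenever }\|x-y\|>R_0. \tag{S11}$$

Iteration then gives exponential decay. Our derivations of Eq. (S11) are local, so they also apply on the cylinder away from the seam. Equations (S2) and (S9) then give $\Upsilon_R\to0$ at fixed $\beta$.

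### Equal periods

Call $x$ *singular* if $|v(\phi+\omega x)-\mu|<\sqrt J$. For an integer $D\ge1$, form clusters by linking singular sites at distance at most $2D$. We claim that, for $J$ below an absolute constant,

$$\text{all clusters have at most }4(4D+1)^2\text{ sites}\quad\Longrightarrow\quad T_c\le J^{D/8}. \tag{S12}$$

If $x$ is at distance at least $D$ from all singular sites, use Eq. (S5). Otherwise, let $B$ be the set of sites within distance $D$ of the nearest cluster. Every site of $\partial B$ is at distance at least $D$ from all singular sites. Lemma 2 followed by Eq. (S5) gives the contraction factor $C(1+D^4J\beta)^2(100\sqrt J)^D$. For $T\ge J^{D/8}$, this is at most $CD^8(100J^{1/4})^D\le1/2$, which proves Eq. (S12).

**Lemma 8.** *Suppose that $\mathrm{dist}(\mathrm{Re}\,\omega z,\mathbb Z)\ge\zeta$ for all $z\in\mathbb Z[i]$ with $0<|z|<R_1$, and that $J\le c\zeta^{12}$. Then, for all $\phi$ and $\mu$, the hypothesis of Eq. (S12) holds whenever $1\le D\le cR_1^{1/3}$.*

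*Proof.* Let $x$ and $x+d$ be singular, with $0<\|d\|\le2D$. Write $\xi_1+i\xi_2=2\pi[\phi+\omega(x+d/2)]$ and $\alpha_1+i\alpha_2=\pi\omega d$. The sum and difference of the two conditions are

$$\cos\alpha_1\cos\xi_1+\cos\alpha_2\cos\xi_2=\mu+O(\sqrt J),$$

$$\sin\alpha_1\sin\xi_1+\sin\alpha_2\sin\xi_2=O(\sqrt J).$$

Eliminating $\xi_2$ gives, for $u=\cos\xi_1$,

$$\cos^2\!\alpha_2\sin^2\!\alpha_1\,(1-u^2)-\sin^2\!\alpha_2\,\big[\cos^2\!\alpha_2-(\mu-u\cos\alpha_1)^2\big]=O(\sqrt J).$$

The coefficient of $u^2$ is $\sin(\alpha_2-\alpha_1)\sin(\alpha_2+\alpha_1)$. By the hypothesis with $z=(1\pm i)d$, its modulus is at least $4\zeta^2$. Thus $\xi_1$ lies in one of four arcs, determined by $d$ and $\mu$, of length $C(\sqrt J/\zeta^2)^{1/4}<2\pi\zeta$.

Two sites $x$ less than $R_1$ apart cannot share an arc. So each $d$ occurs at most four times in a set of diameter less than $R_1$. A connected set of $4(4D+1)^2+1$ singular sites has diameter $O(D^3)<R_1$, and a spanning tree of it would repeat some $d$ five times. ∎

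*Proof of Theorem 2(b).* For given $z\neq0$, the angles with $\mathrm{dist}(\mathrm{Re}\,e^{i\theta}z,\mathbb Z)<\epsilon$ have measure at most $C\sqrt{\epsilon|z|}$. With $\epsilon=|z|^{-6}$, this is summable over $z$. For almost every angle we may thus take $\zeta=R_1^{-6}/C$. Choose $R_1=J^{-1/100}$ and apply Lemma 8. ∎

*Proof of Theorem 2(a).* Lemma 2 with a single site always gives $T_c\le32J$. This covers bounded $\ell$, so we take $\ell$ large.

A commensurate rotation has the form $\omega=(p+ip')/\ell^2$, where $(p,p',\ell^2)$ is a primitive Pythagorean triple. If $\mathrm{Re}\,\omega z$ is an integer, with $z=z_1+iz_2$, then $pz_1\equiv p'z_2\pmod{\ell^2}$. Squaring and using $p'^2\equiv-p^2$ shows that $\ell^2$ divides $|z|^2$. Lemma 8 therefore applies with $R_1=\ell$ and $\zeta=\ell^{-2}$. This gives the first bound.

For the second bound we use a theorem of Beukers and Smyth [18]. A complex Laurent polynomial in two variables, whose Newton polygon has area $\mathcal A$, either has at most $22\mathcal A$ zeros at pairs of roots of unity, or has a binomial factor.

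The equation $v(\phi+\omega x)=\mu$ is such a polynomial equation in the roots of unity $Y_1=e^{2\pi i\,\mathrm{Re}\,\omega x}$ and $Y_2=e^{2\pi i\,\mathrm{Im}\,\omega x}$. Its Newton polygon is a diamond of area 2. If it has a binomial factor, it must split into two factors, $Y_1Y_2=\text{const}$ and $Y_1/Y_2=\text{const}$.

By the divisibility just shown, sites less than $\ell/\sqrt2$ apart have distinct values of each of $Y_1$, $Y_1Y_2$ and $Y_1/Y_2$. Hence, in either case, a set of diameter less than $\ell/\sqrt2$ contains at most 44 solutions.

Up to translation, there are finitely many sets of 45 sites with such a diameter. By compactness in $\phi$ and in $\mu\in[-3,3]$, none of them is entirely singular once $J<J_0(\ell)$. With $D=\lfloor\ell/100\rfloor$, all clusters then have at most 44 sites, and Eq. (S12) applies. ∎

### Near an admissible geometry

*Proof of Theorem 2(c).* Let $L\ge L_0$ be the largest power of two with $|\omega'-\omega|\le L^{-4}$. On $Q_{2L}(x)$, the potential differs by at most $CL^{-3}\le\eta_\lambda$ from the potential with geometry $\omega$ and displacement $\phi+(\omega'-\omega)x$.

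Since $\mu\in\mathcal M$, the latter potential has a clean radius around $x$. Repeat the two applications of Lemma 2 that led to Eq. (S8), now with $X\le CL\beta$. The contraction factor is at most $(1+CL\beta)^4e^{-\lambda}$. It is below $1/2$ for $T\ge e^{-\lambda/5}$, which proves Eq. (7).

If $\omega'$ has period $\ell$, the rectangles of side at most $2L+1$ have only $O(\ell^2L^4)$ distinct levels. When $\mu$ is at least $e^{-\lambda/5}$ away from all of them, $X\le L^Ce^{\lambda/5}$ at every temperature. The same contraction then holds for all $T$, so $T_c=0$. Along the approximants $L\ge\sqrt\ell/C$, and the remaining $\mu\in\mathcal M$ have measure at most $C\ell^2L^4e^{-\lambda/5}\le\exp(-\ell^c)$. ∎
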